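\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=0.9in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Af}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}

\title[Embeddings of affine surfaces in four-space]{Triple Points and Embeddings of Affine Surfaces in Four-Space over the Algebraic Closure of a Finite Field}
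\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth affine surface over the algebraic closure of a finite field has a closed embedding in $\mathbb A^4$. This lowers the classical bound $5$ to the optimal one. The corresponding statement over the complex numbers is false, by work of Bloch, Murthy and Szpiro. More generally, we show that an affine surface over $\overline{\mathbb F}_p$ with isolated singularities embeds in $\mathbb A^4$ if and only if all its tangent spaces have dimension at most four.

The embedding is obtained by lifting a map to $\mathbb A^3$. Finding the fourth coordinate is an interpolation problem along the double curve, with one linear condition at each triple point. By letting Frobenius permute the triple points cyclically, we merge these conditions into a single trace equation over a finite field, which we solve with character sums.
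\end{abstract}
\maketitle

\section{Introduction}

Let $k=\overline{\FF}_p$, where $p$ is any prime, and let $X$ be an irreducible affine surface over $k$. We study the smallest $n$ for which $X$ has a closed embedding in $\Af^n$, that is, the smallest number of generators of the algebra $k[X]$. Over any algebraically closed field, an affine variety $X$ of dimension $d$ embeds in $\Af^n$ when
\[
n\geq\max\{2d+1,\ \dim TX\},
\]
where $TX$ is the union of the Zariski tangent spaces. This is the theorem of Holme, Kaliman and Srinivas \cite{Holme,Kaliman,Srinivas}. For a smooth surface it gives $n=5$. A general projection to $\Af^4$ may have finitely many double points, and the question is whether a better map avoids them.

In other categories the double points can be removed. Whitney \cite{Whitney} embedded smooth $d$-manifolds in $\mathbb R^{2d}$, and Eliashberg and Gromov \cite{EG} embedded Stein surfaces in $\mathbb C^4$. In algebraic geometry there is an obstruction. Bloch, Murthy and Szpiro \cite{BMS} showed that the top Segre class of the tangent bundle of a smooth $d$-dimensional subvariety $X\subset\Af^{2d}$ vanishes in $\mathrm{CH}_0(X)$, and they found smooth complex affine varieties of each dimension $d\geq1$ that do not embed in $\Af^{2d}$. See \cite{FvS} for the history and for other targets, and \cite{ZC} for a recent use of zero-cycles in the uniqueness problem. Over $\overline{\FF}_p$, the group $\mathrm{CH}_0(X)$ of a smooth affine surface is zero, so this obstruction disappears. To our knowledge, however, the best general bound for surfaces has remained $5$ over this field as well.

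We settle the problem over $\overline{\FF}_p$; see Theorem~\ref{thm:main}: \emph{every smooth affine surface over $\overline{\FF}_p$ has a closed embedding in $\Af^4$}. The same holds for singular surfaces with $\dim TX\leq4$, and an arbitrary affine surface has a finite injective morphism to $\Af^4$. Consequently, for surfaces with isolated singularities the only obstruction to an embedding in $\Af^4$ is local (Corollary~\ref{cor:isolated}), and every smooth affine surface with trivial canonical bundle is a complete intersection of two hypersurfaces in $\Af^4$ (Corollary~\ref{cor:CI}).

The proof starts from a finite map $\pi\colon X\to\Af^2$ and looks for two functions $y,z$ that separate the points of each fiber. Once $y$ is chosen, the difference $z(P)-z(P')$ must be nowhere zero on the double curve of $(\pi,y)\colon X\to\Af^3$. Known results on projective modules let us arrange that this curve carries a nowhere vanishing antisymmetric function $\delta$. The difficulty is to interpolate $\delta$ by the differences of a function on $X$. A surface mapped to $\Af^3$ usually has triple points, and at each of them the three values of $\delta$ must add up to zero; see Proposition~\ref{prop:interpolation}. A general choice of $y$ does not remove these points.

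We meet these conditions by arithmetic. We construct a linear family of functions $y$ and a single function $\eps$ that is invertible on all their double curves, so that $\delta$ may be replaced by $\eps^m\delta$. For suitable members of the family, Frobenius permutes the points lying in the moving triples in one long cycle. All their conditions are then conjugate to one equation
\[
\Tr_{\FF_{Q^3}/\FF_Q}(du^m)=0
\]
in the exponent $m$. This equation has a solution as soon as $u$ has large enough order modulo $\FF_Q^\times$, and we show that this happens for some member of the family.

Several ingredients are classical. Fixing a finite map and correcting the remaining coordinates one at a time is the method of Eliashberg and Gromov \cite{EG}; a finite background map is also used in \cite{FvS}. The results on projective modules come from \cite{MKMR,Murthy,KS,Krishna}. We compute monodromy through incidence varieties as in Harris \cite{Harris}. The search for elements of large order follows the usual approach to primitive roots in function fields \cite{Bilharz}, and the last step uses Singer's difference sets \cite{Singer}.

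Section~\ref{sec:interpolation} sets up the interpolation problem and computes its local obstructions. Section~\ref{sec:pairs} constructs $\delta$ and $\eps$. Section~\ref{sec:trace}, which is independent of the previous two, solves the trace equation. In Section~\ref{sec:monodromy} we study the monodromy of the triple points and prove the separation result, Theorem~\ref{thm:separation}. The embedding results follow in Section~\ref{sec:embedding}, and Section~\ref{sec:questions} lists some problems that remain. Finite fields are essential to the argument, and we obtain no embedding theorem in characteristic zero.

\section{Difference functions and interpolation}\label{sec:interpolation}

From now on $k=\overline{\FF}_p$. Varieties are irreducible and points are closed. A finite-dimensional subspace of an affine $k$-algebra is \emph{large} if it contains all monomials of degree at most $100$ in some set of generators. A large subspace surjects onto the coordinate ring of every closed subscheme of length at most $100$.

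We often use the following dimension count. Let $E$ be a constructible set, let $V$ be an affine space, and let $I\subset E\times V$ be constructible. If each fiber of $I\to E$ is empty or has codimension at least $c$ in $V$, then the fiber of $I$ over a general point of $V$ has dimension at most $\dim E-c$. A set of negative dimension is empty.

In Sections~\ref{sec:interpolation}, \ref{sec:pairs} and \ref{sec:monodromy} we fix a finite surjective morphism $\pi\colon X\to S$ of affine surfaces, with coordinate rings $A=k[S]\subset B=k[X]$. We also fix $0\neq\Delta\in A$ such that $U=S\setminus V(\Delta)$ is smooth and $\pi$ is \'etale over $U$.

\begin{definition}
An \emph{edge} is an unordered pair of distinct points in a fiber of $\pi$ over $U$. A \emph{triple} is an ordered triple of distinct points in such a fiber. The triples form a finite \'etale cover $X_3\to U$. We call $\pi$ \emph{triply transitive} if $X_3$ is nonempty and irreducible.
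\end{definition}

We assume that $\pi$ is triply transitive. Let $X_2\subset X\times_SX$ be the reduced closure of the set of ordered pairs of distinct points over $U$. It is irreducible. Put
\[
R=\{r\in k[X_2]\mid r(P',P)=r(P,P')\},\qquad
M=\{\sigma\in k[X_2]\mid \sigma(P',P)=-\sigma(P,P')\}.
\]
Then $R$ is a two-dimensional affine domain, finite over $A$, and $M$ is a finite $R$-module. Taking differences gives an $A$-linear map
\[
\partial\colon B\longrightarrow M,\qquad \partial h(P,P')=h(P)-h(P').
\]

These objects have a simple local description. Let $b\in U$, and let $\hat A$ be the completion of $A$ at $b$. An element of $B\otimes_A\hat A$ is a family $(h_P)$ of elements of $\hat A$ indexed by $P\in\pi^{-1}(b)$. Kernels commute with flat base change, so $R\otimes_A\hat A$ and $M\otimes_A\hat A$ consist of the symmetric and the antisymmetric families $(\sigma_{PP'})_{P\neq P'}$ in $\hat A$, respectively. This holds also when $p=2$. In particular, the part of $\Spec R$ over $U$ is smooth, its points are the edges, and $M$ is invertible on it.

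By a \emph{zero} of an element $\sigma$ of $M$ or $R$ we always mean an edge at which it vanishes. We write $\Gamma_b(\sigma)$ for the graph on the vertex set $\pi^{-1}(b)$ formed by the zeros of $\sigma$ over $b$. Two functions $y,z\in B$ separate the points of every fiber over $U$ exactly when $\partial y$ and $\partial z$ have no common zero.

The obstruction to interpolating an element of $M$ by a difference function along the curve $\sigma=0$, for $\sigma\in M$, is its class in the finite $A$-module
\[
\Ob(\sigma)=M/(R\sigma+\partial B).
\]

\begin{definition}
A \emph{triple point} of $y\in B$ is a triple $\tau=(P_0,P_1,P_2)$ on which $y$ is constant. It is \emph{simple} if $y_{P_0}-y_{P_1}$ and $y_{P_1}-y_{P_2}$ generate the maximal ideal of $\hat A$. We call $y$ \emph{ordinary} if all its triple points are simple and it takes no value four times on a fiber over $U$. For $\eta\in M$ and any triple $\tau$, set
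\[
\eta[\tau]=\eta(P_0,P_1)+\eta(P_1,P_2)+\eta(P_2,P_0).
\]
\end{definition}

Reordering $\tau$ changes $\eta[\tau]$ at most by a sign, and $(\partial h)[\tau]=0$ for all $h\in B$.

\begin{proposition}\label{prop:interpolation}
Let $b\in U$.
\begin{enumerate}
\item If $\sigma\in M$ and $\Gamma_b(\sigma)$ has no cycle, then $\Ob(\sigma)_b=0$.
\item If $y$ is ordinary, then $\eta\in M$ vanishes in $\Ob(\partial y)_b$ if and only if $\eta[\tau]=0$ for every triple point $\tau$ of $y$ over $b$.
\end{enumerate}
\end{proposition}

\begin{proof}
By faithful flatness, $\eta$ vanishes in $\Ob(\sigma)_b$ if and only if there are $h_P\in\hat A$ with
\[
h_P-h_{P'}\equiv\eta_{PP'}\pmod{\sigma_{PP'}}
\]
for all edges. The congruence is vacuous unless the edge belongs to $\Gamma_b(\sigma)$, so we may treat each connected component of this graph separately. On a tree we solve the equations $h_P-h_{P'}=\eta_{PP'}$ one vertex at a time. This proves (1).

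In (2), the only components with a cycle are the triangles given by triple points. The condition $\eta[\tau]=0$ is necessary, as one sees by adding the three congruences modulo the maximal ideal. Conversely, suppose that it holds. Then $\eta_{P_0P_1}+\eta_{P_1P_2}+\eta_{P_2P_0}$ lies in the maximal ideal, which is generated by $(\partial y)_{P_0P_1}$ and $(\partial y)_{P_1P_2}$. Changing $\eta_{P_0P_1}$ and $\eta_{P_1P_2}$ by multiples of these two elements, we make the sum zero. The three equations are then solvable.
\end{proof}

\begin{example}
Let $s_1,s_2$ be local coordinates at $b$, and suppose that $y$ equals $0,s_1,s_2$ on three sheets. The images of the sheets are three planes through a point, meeting in pairs over the lines $s_1=0$, $s_1=s_2$ and $s_2=0$. We can prescribe the differences $1,1,-2$ along these lines, in cyclic order. We cannot prescribe $1,1,1$ unless $p=3$.
\end{example}

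Over $V(\Delta)$ we need no description of the obstruction. It is enough to know that it is stable under perturbations of high order.

\begin{lemma}\label{lem:stable}
Suppose that $\Ob(\sigma)_b=0$ for all but finitely many $b\in U$. Then every sufficiently large $n$ has the following property: if $\sigma'\equiv\sigma\pmod{\Delta^{n+1}M}$, then $\Delta^n\Ob(\sigma')_b=0$ for all $b\in V(\Delta)$.
\end{lemma}

\begin{proof}
The support of $\Ob(\sigma)$ lies in the disjoint union of $V(\Delta)$ and a finite set. Thus $\Ob(\sigma)$ is the direct sum of a module killed by a power of $\Delta$ and a module on which $\Delta$ acts bijectively. Hence $\Delta^n\Ob(\sigma)=\Delta^{n+1}\Ob(\sigma)$ for large $n$. The modules $\Ob(\sigma)$ and $\Ob(\sigma')$ agree modulo $\Delta^{n+1}$, so $\Delta^n\Ob(\sigma')=\Delta^{n+1}\Ob(\sigma')$ as well. Now apply Nakayama's lemma.
\end{proof}

\section{Antisymmetric pairs without common zeros}\label{sec:pairs}

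We first solve a weaker problem, in which $\partial y$ and $\partial z$ are replaced by arbitrary elements of $M$. We rely on the following known result.

\begin{theorem}\label{thm:known}
Let $R'$ be a reduced affine algebra of dimension $2$ over $\overline{\FF}_p$.
\begin{enumerate}
\item Every local complete intersection ideal of height $2$ in $R'$ is generated by two elements.
\item Every projective $R'$-module of rank $2$ has a free direct summand of rank $1$.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Corollary~1.8]{Krishna}; for smooth maximal ideals it is \cite[Theorem~6.4.1]{KS}. It implies that the subgroup $F^2K_0(R')$ generated by the smooth points of height $2$ is zero. Part (2) then follows from Murthy's splitting theorem \cite[Theorem~3.8]{Murthy}; see also \cite[Theorem~1.2]{Krishna}.

The next lemma goes back to \cite{MKMR}. We deduce it from Theorem~\ref{thm:known} for convenience.

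\begin{lemma}\label{lem:lift}
For every $0\neq f\in R$, the map $\SL_2(R)\to\SL_2(R/f)$ is surjective.
\end{lemma}

\begin{proof}
The ring $R'=R\times_{R/f}R\cong R[x]/(x^2-fx)$ is reduced and affine of dimension $2$. Patching two copies of $R^2$ along $\theta\in\SL_2(R/f)$ gives a projective $R'$-module of rank $2$ with trivial determinant \cite[\S2]{Milnor}. It is free by Theorem~\ref{thm:known}(2). A basis gives $\alpha,\beta\in\mathrm{GL}_2(R)$ with $\theta\alpha\equiv\beta\pmod f$. Divide one column of $\beta\alpha^{-1}$ by its determinant, which is a unit congruent to $1$. The result is a lift of $\theta$ to $\SL_2(R)$.
\end{proof}

The following is a version of the subtraction principle for ideals and projective modules (compare \cite{Murthy}), with control along $V(\Delta)$.

\begin{proposition}\label{prop:subtract}
Let $\sigma_1,\sigma_2\in M$ have finitely many common zeros, and let $e\geq1$. Then there are $\gamma,\delta\in M$ without common zeros such that $\gamma\equiv\sigma_1$ and $\delta\equiv\sigma_2$ modulo $\Delta^eM$.
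\end{proposition}

\begin{proof}
We may assume that there is a common zero. The scheme of common zeros over $U$ is a finite subscheme of the smooth locus of $\Spec R$, locally defined by two equations. By Theorem~\ref{thm:known}(1), its ideal in $R$ has the form $J=(a_1,a_2)$. The module $M$ is free over the semilocal ring of $V(J)$. We can therefore choose $s\in\Delta^eR$, nonzero at each point of $V(J)$, such that $M_s=R_s\mu$ is free of rank one.

The pair $(a_1,a_2)$ is unimodular modulo $s$, so some matrix in $\SL_2(R/s)$ carries it to $(1,0)$. By Lemma~\ref{lem:lift} we may assume that $a_1\equiv1\pmod s$. Then $s$ is invertible modulo $a_1$, and $M/a_1M$ is free on $\mu$. Since $R_s$ is regular and $J$ has height $2$, the element $a_2$ is a nonzerodivisor modulo $a_1$. In $M/a_1M$ we can thus write $\sigma_i=c_ia_2\mu$, where $(c_1,c_2)$ is unimodular over $R/a_1$.

Apply Lemma~\ref{lem:lift} to $f=a_1s$, using $R/f=R/a_1\times R/s$. We obtain a matrix in $\SL_2(R)$ that is the identity modulo $s$ and carries $(c_1,c_2)$ to $(0,1)$ modulo $a_1$. It carries $(\sigma_1,\sigma_2)$ to a pair $(a_1\gamma,\delta)$ with $\gamma,\delta\in M$. The required congruences hold because $a_1\equiv1\pmod s$.

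A common zero $x$ of $\gamma$ and $\delta$ would lie in $V(J)$. The ideal $J_x$ is generated by $a_1\gamma/\mu$ and $\delta/\mu$, and the first of these would lie in $\mathfrak m_xJ_x$. By Nakayama's lemma $J_x$ would be principal, which is impossible since it has height $2$.
\end{proof}

We now turn the first member of the pair into a difference function. At the same time we insert the factor $\eps$, whose powers will correct the second member.

\begin{definition}
An element $\sigma$ of $M$ or $R$ is \emph{sparse} if, for $j=1,2,3$, the set of $b\in U$ such that $\Gamma_b(\sigma)$ has at least $j$ edges has dimension at most $2-j$.
\end{definition}

\begin{proposition}\label{prop:data}
Let $y_0,z_0\in B$. After changing $y_0$ and $z_0$ by elements of $\Delta B$, we can find $n\geq0$, $y_1\in B$, $\delta\in M$ and $\eps\in R$ such that:
\begin{enumerate}
\item $n$ has the property of Lemma~\ref{lem:stable} for $\sigma=\partial y_0$;
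\item $y_1\equiv y_0$, $\delta\equiv\partial z_0$ and $\eps\equiv1$ modulo $\Delta^{n+1}$;
\item $\eps\delta$ is sparse and has no common zero with $\partial y_1$;
\item $\eps(P_0,P_1)\neq\eps(P_1,P_2)$ for some triple $(P_0,P_1,P_2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Add to $y_0$ and $z_0$ general elements of $\Delta V$, where $V\subset B$ is large. Edges and triples form two-dimensional families. By the dimension count, $\partial y_0$ and $\partial z_0$ now have finitely many common zeros, and $y_0$ and $z_0$ each have finitely many triple points. By Proposition~\ref{prop:interpolation}(1), Lemma~\ref{lem:stable} applies to both $\partial y_0$ and $\partial z_0$. Choose $n$ that works for both, and set $e=2n+1$.

Let $\gamma,\delta$ be given by Proposition~\ref{prop:subtract} for the pair $\partial y_0,\partial z_0$. Replace $\delta$ by $\delta+\Delta^er\gamma$, with $r$ general in a large subspace of $R$. This creates no common zero with $\gamma$. Vanishing at $j\leq3$ edges where $\gamma\neq0$ imposes $j$ independent conditions on $r$. Hence the new $\delta$ is sparse.

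Choose $0\neq s\in\Delta^eA$ vanishing at every $b\in U$ over which $\delta$ has a zero. Put $\eps=1+sr'$, with $r'$ general in a large subspace of $R$. Then $\eps$ equals $1$ over $V(s)$. It is sparse by the same count, and it satisfies (4) for a fixed triple over $S\setminus V(s)$. No fiber contains zeros of both $\eps$ and $\delta$, so $\eps\delta$ is sparse.

The element
\[
\gamma'=\eps\gamma+(1-\eps)\delta
\]
agrees with $\gamma$ at the zeros of $\delta$, and with $\delta$ at the zeros of $\eps$. Thus it has no common zero with $\eps\delta$. It is congruent to $\partial y_0$ modulo $\Delta^eM$, so
\[
\gamma'=\partial y_0+\Delta^{n+1}\lambda\qquad\text{with }\lambda\in\Delta^nM.
\]
The module $\Ob(\eps\delta)$ vanishes over $U$, because a graph with at most two edges has no cycle. Over $V(\Delta)$ it is killed by $\Delta^n$, because $\eps\delta\equiv\partial z_0\pmod{\Delta^{n+1}M}$. Therefore $\lambda\equiv\partial h\pmod{R\eps\delta}$ for some $h\in B$. The function $y_1=y_0+\Delta^{n+1}h$ satisfies $\partial y_1\equiv\gamma'\pmod{R\eps\delta}$, which completes the proof.
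\end{proof}

Fix these data, and consider the $A$-module
\[
H=\{h\in\Delta^{n+1}B\mid\partial h\in R\eps\delta\}.
\]

\begin{corollary}\label{cor:criterion}
Let $y\in y_1+H$ be ordinary. Suppose that there is $m\geq0$ such that $(\eps^m\delta)[\tau]=0$ for all triple points $\tau$ of $y$. Then there is $z\in z_0+\Delta B$ such that $\partial y$ and $\partial z$ have no common zero.
\end{corollary}

\begin{proof}
Write $\eps^m\delta=\partial z_0+\Delta\eta$ with $\eta\in\Delta^nM$. We have $\eta[\tau]=0$ at all triple points of $y$, so the class of $\eta$ in $\Ob(\partial y)$ vanishes over $U$ by Proposition~\ref{prop:interpolation}(2). It vanishes over $V(\Delta)$ because $\partial y\equiv\partial y_0\pmod{\Delta^{n+1}M}$. Hence $\eta\equiv\partial h\pmod{R\,\partial y}$ for some $h\in B$.

For $z=z_0+\Delta h$ we get $\partial z\equiv\eps^m\delta\pmod{R\,\partial y}$. Since $\partial y\equiv\partial y_1\pmod{R\eps\delta}$, neither $\eps$ nor $\delta$ vanishes at a zero of $\partial y$. Thus $\partial z$ does not vanish there.
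\end{proof}

\section{Trace equations over finite fields}\label{sec:trace}

This section contains the arithmetic part of the proof. We begin with a standard property of Singer's difference set \cite{Singer}.

\begin{lemma}\label{lem:Singer}
Let $Q$ be a prime power, and let $d,u\in\FF_{Q^3}^\times$. Suppose that $u$ generates a subgroup of index $i\leq\sqrt Q$ in $\FF_{Q^3}^\times/\FF_Q^\times$. Then $\Tr_{\FF_{Q^3}/\FF_Q}(du^m)=0$ for some $m\geq0$.
\end{lemma}

\begin{proof}
View the quotient group as the projective plane over $\FF_Q$. The classes of trace zero form a line $\Lambda$, with $Q+1$ points. The trace form is nondegenerate, so for each class $a\neq1$ the line $a\Lambda$ is different from $\Lambda$ and meets it in one point. Thus $a$ is a quotient of two elements of $\Lambda$ in exactly one way. For every nontrivial character $\chi$ it follows that
\[
\Bigl|\sum_{x\in\Lambda}\chi(x)\Bigr|^2=Q+1+\sum_{a\neq1}\chi(a)=Q.
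\]
Summing over the $i$ characters that are trivial on $u$, we find that the coset $d\langle u\rangle$ contains at least $\bigl(Q+1-(i-1)\sqrt Q\bigr)/i>0$ points of $\Lambda$.
\end{proof}

\begin{proposition}\label{prop:trace}
Let $Z$ be a smooth affine variety over $k$, let $t\geq1$, and let $w$ be an automorphism of $Z$ with $w^{3t}=1$. Let $d,u\in k[Z]^\times$, and put $d_j=d\circ w^j$ and $u_j=u\circ w^j$ for $j\in\ZZ/3t$. Assume that
\begin{equation}\label{eq:independent}
\prod_ju_j^{a_j}\text{ is nonconstant for all }0\neq(a_j)\in\ZZ^{3t}\text{ with }a_j+a_{j+t}+a_{j+2t}=0\text{ for every }j.
\end{equation}
Then there are $\zeta\in Z$ and $m\geq0$ such that
\begin{equation}\label{eq:sums}
\bigl(d_ju_j^m+d_{j+t}u_{j+t}^m+d_{j+2t}u_{j+2t}^m\bigr)(\zeta)=0\qquad\text{for every }j.
\end{equation}
\end{proposition}

\begin{proof}
Choose a finite field $\FF_{q_0}$ over which $Z,w,d,u$ are defined. Let $q$ be a power of $q_0$, let $F$ be the $q$-power Frobenius, and set
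\[
D=\dim Z,\qquad Q=q^t,\qquad N=Q^2+Q+1,\qquad Z_q=\{\zeta\in Z\mid F\zeta=w\zeta\}.
\]
Then $Z_q$ is the set of rational points of the twisted $\FF_q$-form of $Z$ with Frobenius $w^{-1}F$.

For $\zeta\in Z_q$ we have $u_j(\zeta)=u(\zeta)^{q^j}$ and $d_j(\zeta)=d(\zeta)^{q^j}$. In particular $u(\zeta),d(\zeta)\in\FF_{Q^3}^\times$, and the left side of \eqref{eq:sums} is the $q^j$-th power of
\[
\Tr_{\FF_{Q^3}/\FF_Q}\bigl(d(\zeta)u(\zeta)^m\bigr).
\]
The map $a\mapsto a^{Q-1}$ identifies $\FF_{Q^3}^\times/\FF_Q^\times$ with the group $\mu_N$ of $N$-th roots of unity. It sends $u(\zeta)$ to $v(\zeta)$, where $v=u_t/u_0$. By Lemma~\ref{lem:Singer}, it suffices to find $q$ and $\zeta\in Z_q$ such that $v(\zeta)$ generates a subgroup of index at most $\sqrt q$ in $\mu_N$.

Consider the torus
\[
\mathbb T=\{(x_j)\in\mathbb G_m^{\ZZ/3t}\mid x_jx_{j+t}x_{j+2t}=1\text{ for all }j\}\cong\mathbb G_m^{2t},
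\]
on which we let $w$ act by $(x_j)\mapsto(x_{j+1})$. The morphism $\phi=(v\circ w^j)_j\colon Z\to\mathbb T$ commutes with $w$ and $F$, so it is defined over $\FF_q$ for the twisted forms. The coordinate $x_0$ identifies the group of rational points of the twisted torus with $\mu_N$. The Lang isogeny attaches to each character $\chi$ of $\mu_N$ a rank one $\ell$-adic sheaf $\mathcal L_\chi$ with trace function $\chi$ \cite[Sommes trig., \S1]{SGA}. Over $k$ these are Kummer sheaves on $\mathbb T$. They are pairwise nonisomorphic over $k$, because the Lang cover is geometrically connected.

Condition \eqref{eq:independent} says that $\phi^*$ embeds the character lattice $X^*(\mathbb T)$ in $k[Z]^\times/k^\times$, which is a finitely generated free abelian group. Let $c$ be the order of the torsion subgroup of the cokernel. A Kummer sheaf corresponds to a class $\lambda/r\in X^*(\mathbb T)\otimes\mathbb Q/\ZZ$ with $p\nmid r$, and its pullback is trivial exactly when $\lambda\circ\phi$ is an $r$-th power in $k[Z]^\times$. There are at most $c$ such classes. Hence $\phi^*\mathcal L_\chi$ is geometrically nontrivial for all but at most $c$ characters $\chi$, and $c$ is independent of $q$.

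By Katz \cite[Theorem~12]{Katz}, the sum of the compactly supported Betti numbers of $Z$ with coefficients in the pullback by $\phi$ of a Kummer sheaf is at most a constant $C$ depending only on $Z$ and $\phi$. For a geometrically nontrivial pullback, $H_c^{2D}$ vanishes. The trace formula and Deligne's bound on weights \cite[Th\'eor\`eme~3.3.1]{Deligne} therefore give
\[
\Bigl|\sum_{\zeta\in Z_q}\chi(v(\zeta))\Bigr|\leq Cq^{D-1/2}
\]
for all but at most $c$ characters. They also give the bound $Cq^D$ for every character, and $|Z_q|\geq q^D-Cq^{D-1/2}$.

Let $i$ divide $N$. Averaging over the characters with $\chi^i=1$, we obtain
\[
\#\{\zeta\in Z_q\mid v(\zeta)\text{ is an $i$-th power in }\mu_N\}\leq\frac{cC}{i}\,q^D+Cq^{D-1/2}.
\]
Sum this over the divisors $i>\sqrt q$. Since $N\leq3q^{2t}$ and $t$ is fixed, $N$ has $O(q^{1/4})$ divisors. Thus $v(\zeta)$ generates a subgroup of index greater than $\sqrt q$ for only $O(q^{D-1/4})$ points of $Z_q$. For large $q$, some point of $Z_q$ is not among them.
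\end{proof}

\section{Monodromy of triple points and separation of fibers}\label{sec:monodromy}

We return to the data $y_1,\delta,\eps,H$ of Section~\ref{sec:pairs}. The $A$-module $M/R\eps\delta$ is torsion, so there is $0\neq g\in\Delta^{n+1}A$ with $gM\subset R\eps\delta$. Then $gB\subset H$, and $\eps$ and $\delta$ have no zeros over $U'=S\setminus V(g)\subset U$. Let $X_3'\subset X_3$ be the open set of triples over $U'$.

Choose a finite-dimensional subspace $W\subset H$ that generates $H$ as an $A$-module and contains $gV$ for a large subspace $V\subset B$. We look for $y$ in the affine space $\cY=y_1+W$. A member of $\cY$ can be prescribed arbitrarily on any subscheme of $\pi^{-1}(U')$ of length at most $100$.

For $1\leq j\leq9$, let $I_j\subset\cY\times(X_3')^j$ consist of the tuples $(y,\tau_1,\ldots,\tau_j)$ in which the $\tau_i$ are pairwise disjoint triple points of $y$. Disjoint triples impose $2j$ independent conditions. So $I_j$ is an affine bundle over a dense open subset of $(X_3')^j$, and in particular it is irreducible.

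\begin{lemma}\label{lem:family}
There is a dense open subset $\cY^\circ\subset\cY$ such that every $y\in\cY^\circ$ is ordinary and has all its triple points in $X_3'$, and such that $I_1\to\cY$ is finite \'etale over $\cY^\circ$ of degree $6t_0$, with $t_0\geq9$.
\end{lemma}

\begin{proof}
Let $b\in U$. By flatness, $H\otimes_A\hat A$ consists of the families $(h_P)$ with $h_P\equiv h_{P'}$ modulo $(\eps\delta)_{PP'}$ for all edges. Since $W$ generates $H$, the restrictions of its elements to $\pi^{-1}(b)$ are exactly the functions that are constant on each connected component of $\Gamma_b(\eps\delta)$.

A triple that contains a zero of $\eps\delta$ is not a triple point of any $y\in\cY$, by Proposition~\ref{prop:data}(3). Consider any other triple over $b$. If $\Gamma_b(\eps\delta)$ has at most one edge, the triple meets three components, so it imposes two conditions on $y$. For the finitely many remaining $b$ the graph has two edges. The triple then meets at least two components and imposes at least one condition. Since $\dim(U\setminus U')\leq1$, a general $y$ has no triple point over $U\setminus U'$.

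Over $U'$, taking one value at four given points has codimension $3$ in $\cY$. Having a nonsimple triple point at a given triple also has codimension $3$, since the values and first derivatives at its points can be prescribed freely. Hence a general $y$ is ordinary.

By the Jacobian criterion, $I_j\to\cY$ is \'etale wherever all the $\tau_i$ are simple. We can prescribe nine disjoint simple triple points, since this involves a subscheme of length $81$. Therefore $I_9\to\cY$ is dominant, and a general $y$ has at least nine disjoint triple points. Finally, the generically finite map $I_1\to\cY$ is finite over a dense open set. Its degree is a multiple of $6$ because each triple has six orderings.
\end{proof}

The next lemma verifies condition \eqref{eq:independent} for a single triple.

\begin{lemma}\label{lem:one-triple}
For $i\in\ZZ/3$, let $\eps_i$ be the unit $\eps(P_i,P_{i+1})$ on $X_3'$.
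\begin{enumerate}
\item If $a_0+a_1+a_2=0$ and $\eps_0^{a_0}\eps_1^{a_1}\eps_2^{a_2}$ is constant, then $a_0=a_1=a_2=0$.
\item Every nonempty open subset of $X_3'$ contains a triple $\tau$ with $(\eps^m\delta)[\tau]=0$ for some $m\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The exponent vectors in (1) form an $S_3$-stable subgroup of the lattice of vectors with sum zero. The corresponding rational representation is irreducible, so this subgroup is zero or has finite index. In the second case $\eps_0/\eps_1$ is a constant $\kappa$, since $X_3'$ is irreducible. Exchanging $P_0$ and $P_2$ gives $\kappa^2=1$. Rotating the triple gives $\eps_1/\eps_2=\eps_2/\eps_0=\kappa$, and so $\kappa^3=1$. Thus $\kappa=1$, contrary to Proposition~\ref{prop:data}(4).

For (2), shrink the open set so that it is affine and stable under rotation. Then apply Proposition~\ref{prop:trace} with $t=1$, $u=\eps_0$ and $d=\delta(P_0,P_1)$.
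\end{proof}

We regard $S_3\wr S_t$ as the group of permutations of $3t$ letters that preserve a partition into $t$ blocks of size three.

\begin{lemma}\label{lem:group}
Let $t\geq9$ be odd. Suppose that $G\subset S_3\wr S_t$ is transitive on sequences of six distinct blocks, each equipped with an ordering. Then $G$ contains $A_3^t$ and a cycle of length $3t$.
\end{lemma}

\begin{proof}
The image of $G$ in $S_t$ is $6$-transitive. By the classification of finite simple groups, every such group contains $A_t$ \cite[Theorem~4.11]{Cameron}.

Let $K=G\cap S_3^t$, and let $G'\subset G$ be the subgroup preserving each of the first three blocks. Then $G'$ maps onto $S_3^3$, while $G'/K$ is $A_{t-3}$ or $S_{t-3}$. A solvable quotient of $G'/K$ has order at most $2$. Hence the image of $K$ in $S_3^3$ has index at most $2$, and so it maps onto the product of some two of the three factors. Conjugating in $G$, we see that $K$ maps onto the product of any two factors of $S_3^t$.

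Fix a block $i$. Squaring an element of $K$ that is a $3$-cycle on this block gives an element of $K\cap A_3^t$ that is nontrivial on it. Choose such an element $x$ with minimal support. Suppose that $x$ is also nontrivial on a block $j\neq i$. Take $x'\in K$ that is a transposition on block $i$ and the identity on block $j$. The commutator $[x,x']$ lies in $K\cap A_3^t$, is nontrivial on block $i$, and has smaller support. This is a contradiction. Hence $A_3^t\subset G$.

Since $t$ is odd, some $w_0\in G$ permutes the blocks in a $t$-cycle. So does $w_0^2$, and $(w_0^2)^t\in A_3^t$. Multiplying $w_0^2$ by a $3$-cycle on the first block if necessary, we get an element $w$ that permutes the blocks in a $t$-cycle and whose $t$-th power is a $3$-cycle on the first block. Then $w$ is a cycle of length $3t$.
\end{proof}

\begin{theorem}\label{thm:separation}
Let $\pi\colon X\to S$ be a finite surjective morphism of affine surfaces over $\overline{\FF}_p$. Let $0\neq\Delta\in k[S]$ be such that $U=S\setminus V(\Delta)$ is smooth and $\pi$ is \'etale over $U$. Assume that $\pi$ is triply transitive. Then for all $y_0,z_0\in k[X]$ there are $y,z\in k[X]$, congruent to $y_0,z_0$ modulo $\Delta$, such that $(y,z)$ is injective on $\pi^{-1}(b)$ for every $b\in U$.
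\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:data}, and let $\cY^\circ$ and $t_0$ be as in Lemma~\ref{lem:family}. By Corollary~\ref{cor:criterion}, it suffices to find $y\in\cY^\circ$ and $m\geq0$ with $(\eps^m\delta)[\tau]=0$ at all triple points of $y$.

\emph{Parity.} If $t_0$ is odd, put $Y=\cY^\circ$, $t=t_0$, $m_0=0$ and $\nu=1$, and call all triple points \emph{moving}.

If $t_0$ is even, we fix one triple point in advance. The part of $I_1$ over $\cY^\circ$ has nonempty open image in $X_3'$. By Lemma~\ref{lem:one-triple}(2), this image contains a triple $\tau_0$ with $(\eps^{m_0}\delta)[\tau_0]=0$ for some $m_0\geq0$. Every element of $k^\times$ is a root of unity, so there is $\nu\geq1$ with $\eps^\nu=1$ on the three edges of $\tau_0$. Then
\begin{equation}\label{eq:fixed}
(\eps^{m_0+\nu m}\delta)[\tau_0]=0\qquad\text{for all }m\geq0.
\end{equation}
Let $Y$ be the set of $y\in\cY^\circ$ having $\tau_0$ as a triple point, and put $t=t_0-1$. Call a triple point \emph{moving} if it is not a reordering of $\tau_0$. Moving triple points are disjoint from $\tau_0$, because $y$ is ordinary.

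In both cases $Y$ is a nonempty open subset of an affine space, and we shrink it so that it is affine. The moving triple points form a finite \'etale cover of $Y$ of degree $6t$, where $t\geq9$ is odd.

\emph{Monodromy.} Consider the tuples $(y,(P_j)_{j\in\ZZ/3t})$ such that $y\in Y$ and the triples $(P_j,P_{j+t},P_{j+2t})$, for $0\leq j<t$, are pairwise disjoint moving triple points of $y$. They form a torsor over $Y$ under $S_3\wr S_t$, whose blocks are the residue classes modulo $t$. Let $Z$ be a connected component, and let $G$ be its stabilizer. Then $Z$ is a smooth affine variety, and $G$ is the monodromy group.

For $r\leq6$, the cover of $Y$ formed by sequences of $r$ disjoint moving triple points is irreducible. Indeed, it is open in an affine bundle over a dense open subset of $(X_3')^r$, since seven disjoint triples impose independent conditions on $\cY$. The case $r=1$ shows that each block defines a dominant map $Z\to X_3'$. The case $r=6$ shows that Lemma~\ref{lem:group} applies to $G$. After relabeling the points along a cycle of length $3t$ in $G$, we may assume that $Z$ is stable under
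\[
w\colon(y,(P_j))\longmapsto(y,(P_{j+1})).
\]
The blocks are still the residue classes modulo $t$.

\emph{The exponent.} Define units on $Z$ by
\[
u=\eps(P_0,P_t)^\nu,\qquad d=(\eps^{m_0}\delta)(P_0,P_t).
\]
We check \eqref{eq:independent}. Suppose that $\prod u_j^{a_j}$ is constant and that the exponents add up to zero on each block. By Lemma~\ref{lem:group}, the rotation of a single block belongs to $G$. Apply it to the monomial and divide by the original one. The result is a constant monomial in the three functions $u_j$ of that block. By Lemma~\ref{lem:one-triple}(1) and the dominance of $Z\to X_3'$, its exponents vanish. This says that $a_j=a_{j+t}=a_{j+2t}$ on that block, so these three exponents are zero.

Proposition~\ref{prop:trace} now gives a point $(y,(P_j))\in Z$ and $m\geq0$ such that $(\eps^{m_0+\nu m}\delta)[\tau]=0$ for all moving triple points of $y$. If there is a fixed triple point, it is covered by \eqref{eq:fixed}.
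\end{proof}

\section{Embeddings in \texorpdfstring{$\Af^4$}{A4}}\label{sec:embedding}

It remains to choose the finite map and the initial functions $y_0,z_0$.

\begin{lemma}\label{lem:projection}
Let $X$ be an affine surface, and let $V\subset k[X]$ be large. A general pair in $V^2$ defines a finite, generically \'etale and triply transitive morphism $\pi\colon X\to\Af^2$.
\end{lemma}

\begin{proof}
Finiteness is Noether normalization. Let $E$ consist of the tuples $(\pi,P_0,P_1,P_2)$, where $\pi\in V^2$ and the $P_i$ are distinct smooth points at which $\pi$ is \'etale and takes the same value. Since $V$ is large, $E$ is nonempty. The projection $E\to V^2$ is smooth, and each fiber is \'etale over $\Af^2$. In particular, a general fiber is nonempty, and a general $\pi$ is generically \'etale.

In $E\times_{V^2}E$, consider the open subset where the two triples have different images in $\Af^2$. It is dense in every fiber over $V^2$. It is also open in a vector bundle over the variety of six distinct smooth points of $X$. Hence $E\times_{V^2}E$ is irreducible. It follows that the generic fiber of $E\to V^2$ is geometrically irreducible, so a general fiber is irreducible. The scheme $X_3$ is a nonempty open subset of that fiber.
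\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be an irreducible affine surface over $\overline{\FF}_p$.
\begin{enumerate}
\item There is a finite injective morphism $X\to\Af^4$.
\item Suppose that $\dim T_xX\leq4$ for all $x\in X$, with equality for at most finitely many $x$. Then $X$ has a closed embedding in $\Af^4$.
\end{enumerate}
In particular, every smooth affine surface over $\overline{\FF}_p$ has a closed embedding in $\Af^4$.
\end{theorem}

\begin{proof}
Let $V\subset k[X]$ be large. Choose a general $\pi\in V^2$, then $\Delta\neq0$ such that $\pi$ is \'etale outside $V(\Delta)$, and then a general $(y_0,z_0)\in V^2$. The pairs of distinct points in a fiber over $V(\Delta)$ form a set of dimension at most $1$. Each pair imposes two conditions on $(y_0,z_0)$. Hence $(y_0,z_0)$ is injective on these fibers.

By Lemma~\ref{lem:projection}, Theorem~\ref{thm:separation} applies and gives $y,z$. They agree with $y_0,z_0$ on every scheme-theoretic fiber over $V(\Delta)$. Thus $f=(\pi,y,z)$ is injective. It is finite because $\pi$ is finite. This proves (1).

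Under the hypothesis of (2), the pairs consisting of a point $x\in X$ and a line in $T_xX$ form a set of dimension $3$. Annihilating such a line imposes four conditions on an element of $V^4$. We may therefore assume that $(\pi,y_0,z_0)$ is unramified. Then $(y,z)$ embeds every scheme-theoretic fiber of $\pi$ over $V(\Delta)$ in $\Af^2$. It also embeds the other fibers, which are reduced. So $f$ is finite, injective and unramified, and hence it is a closed embedding.
\end{proof}

\begin{example}
The bound cannot be lowered. Let $X$ be the complement of a smooth conic in $\PP^2$. Then $\operatorname{Pic}X=\ZZ/2$, and the canonical bundle $\mathcal O_X(-3)$ is its nonzero element. A smooth surface in $\Af^3$ has trivial canonical bundle, so $X$ does not embed in $\Af^3$.
\end{example}

\begin{corollary}\label{cor:isolated}
Let $X$ be an affine surface over $\overline{\FF}_p$ with isolated singularities, for instance a normal one, and let $n\geq4$. Then $X$ has a closed embedding in $\Af^n$ if and only if $\dim T_xX\leq n$ for all $x\in X$.
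\end{corollary}

\begin{proof}
The condition is clearly necessary. It is sufficient by Theorem~\ref{thm:main} if $n=4$, and by the theorem of Holme, Kaliman and Srinivas if $n\geq5$.
\end{proof}

\begin{corollary}\label{cor:CI}
A smooth affine surface $X$ over $k=\overline{\FF}_p$ has trivial canonical bundle if and only if $k[X]\cong k[x_1,x_2,x_3,x_4]/(f_1,f_2)$ for some $f_1,f_2$.
\end{corollary}

\begin{proof}
A smooth complete intersection in $\Af^4$ has trivial canonical bundle by adjunction. Conversely, embed $X$ in $\Af^4$, with ideal $I$. The module $\operatorname{Ext}^1(I,k[\Af^4])$ is the canonical module of $X$. If it is cyclic, Serre's construction \cite{Serre} presents $I$ as a quotient of a projective module of rank $2$. That module is free by the Quillen--Suslin theorem \cite{Quillen}.
\end{proof}

\begin{remark}
Take a smooth complex affine surface that does not embed in $\Af^4$, as in \cite{BMS}. Spread it out to a smooth family with geometrically irreducible fibers over a finitely generated subring of $\mathbb C$. By Theorem~\ref{thm:main}, the geometric fiber over every closed point embeds in $\Af^4$, while the geometric generic fiber does not. Thus embeddability in $\Af^4$ is not a constructible property of smooth affine surfaces.
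\end{remark}

\section{Further directions}\label{sec:questions}

\subsection{Other ground fields}
The ground field enters the proof in two ways. Theorem~\ref{thm:known} removes the obstruction coming from zero-cycles, and Frobenius and roots of unity handle the triple points. The first step has an evident substitute in the vanishing of the Segre class. We know of no substitute for the second.

\begin{question}
Does every smooth complex affine surface with vanishing top Segre class embed in $\Af^4$? Is this true for rational surfaces?
\end{question}

\subsection{Fields of definition}
If $X$ is defined over a finite field, our embedding is defined over an extension whose degree we do not control. An extension is sometimes needed, since $X$ may have more rational points than $\Af^4$.

\begin{question}
Let $X$ be a smooth, geometrically irreducible affine surface over $\FF_q$ that has, in each degree, no more closed points than $\Af^4_{\FF_q}$. Does $X$ embed in $\Af^4$ over $\FF_q$?
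\end{question}

\subsection{Projective surfaces}
The double point formula prevents most smooth projective surfaces from embedding in $\PP^4$. It does not exclude injective maps that are ramified. Our construction gives no control at infinity, so it does not decide the projective form of Theorem~\ref{thm:main}(1).

\begin{question}
Does every projective surface over $\overline{\FF}_p$ have an injective morphism to $\PP^4$?
\end{question}

\end{document}
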